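\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ed}{ed}
\newcommand{\Kb}{{\overline K}}
\newcommand{\N}{\mathcal N}

\begin{document}

\title[Cyclicity of division algebras of degree five]{Square-zero elements, the Segre cubic and the cyclicity of division algebras of degree five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every central division algebra of degree $5$ is cyclic, provided that the polynomial $X^2-X-1$ has a root in its center. This solves the cyclicity problem in degree $5$ over all fields containing a primitive fifth root of unity and over all fields of characteristic $5$. In particular, the essential dimension of $\mathrm{PGL}_5$ over $\mathbb C$ equals $2$. The proof starts from five conjugate square-zero elements with sum zero. The squares of their linear combinations sweep out a Segre cubic, and after one linear condition is imposed, a constraint on the characteristic polynomial extends from this cubic to its linear span. The problem then reduces to the isotropy of a quadratic form, which follows from Springer's theorem.
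\end{abstract}

\maketitle

\tableofcontents

\subsection{Motivation}
A central division algebra $A$ of degree $m$ over a field $K$ is called \emph{cyclic} if it contains a cyclic extension of $K$ of degree $m$. When $K$ contains a primitive $m$-th root of unity $\zeta$, this means that $A$ is a symbol algebra:
$$
A\simeq (a,b)_\zeta=K\langle x,y\rangle/(x^m-a,\ y^m-b,\ xy-\zeta yx).
$$
Algebras of degree $2$ are cyclic, and Wedderburn \cite{We} proved in 1921 that algebras of degree $3$ are cyclic too. Albert \cite{Al1} found non-cyclic algebras of degree $4$, and Amitsur \cite{Am} found algebras with no Galois maximal subfield at all, in every degree divisible by $8$ or by the square of an odd prime. These constructions say nothing about prime degree. Whether every division algebra of prime degree is cyclic is the \emph{cyclicity problem}, usually attributed to Albert. It opens the list of problems in \cite{ABGV}, and its first unsolved case has been degree $5$.

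Let us recall what was known in this case. Brauer \cite{Br} showed that an algebra of degree $5$ becomes cyclic after a tower of two quadratic extensions and one cubic extension. Rowen and Saltman \cite{RS} proved that an algebra of odd degree $m$ split by a dihedral extension of degree $2m$ is cyclic if the center contains a primitive $m$-th root of unity; see also \cite{MT}. Matzri \cite{Ma} removed the assumption on roots of unity for $m=5$. Cyclicity is also known over special fields, such as local and global fields and function fields of $p$-adic curves with $p\neq5$ \cite{Sa}. Over general fields, Lorenz, Reichstein, Rowen and Saltman \cite{LRRS} showed that an algebra of degree $5$ can be defined using $6$ parameters, whereas a symbol algebra needs only $2$.

Our main result is the following.

\begin{thm}\label{main}
Let $K$ be a field in which the polynomial $X^2-X-1$ has a root. Then every central division algebra of degree $5$ over $K$ is cyclic.
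\end{thm}

In characteristic different from $2$ the hypothesis says that $5$ is a square in $K$. It holds in characteristic $5$. It also holds whenever $K$ contains a primitive fifth root of unity $\zeta$, since $1+\zeta+\zeta^{-1}$ is then a root. In particular, the theorem applies to every field containing an algebraically closed field. For a field that does not satisfy the hypothesis, we obtain cyclicity only after adjoining the root.

\subsection{Plan of the paper}
Sections \ref{sec special}--\ref{sec cyclic} deal with characteristic $0$.

In Section \ref{sec special} we call an element of $A$ \emph{special} if its reduced characteristic polynomial has the shape
$$
X(X^2+lX+q)^2-d.
$$
Here $l$ is a linear form and $q$ is a quadratic form in the element. Special elements are cut out by a cubic form $F_3$ and a quartic form $F_4$. If $\Trd(y)=\Trd(y^3)=0$ then $y^2$ is special, and we compute the differentials of $F_3$ and $F_4$ at such a point (Lemma \ref{squares}).

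In Section \ref{sec quintuples} we find five conjugate elements $n_1,\dots,n_5$ of $A\otimes_K\Kb$ with $n_i^2=0$ and $\sum n_i=0$. They vary in a $K$-vector space $\N$ of dimension at least $6$. Every linear combination $y$ of the $n_i$ satisfies $\Trd(y)=\Trd(y^3)=0$.

Section \ref{sec segre} contains the main step. The map $y\mapsto y^2$ is given by quadrics through five points of $\mathbb P^3$, so it factors through the Segre cubic in $\mathbb P^4$. The forms $F_3$ and $F_4$ vanish on this cubic. We show that a single linear condition on $\N$ makes them vanish on it to second order, and hence on all of $\mathbb P^4$. This gives the following statement (Propositions \ref{all special} and \ref{injective}), which needs no assumption on $\sqrt5$.

\begin{thm}\label{subspace}
Let $A$ be a central division algebra of degree $5$ over a field $K$ of characteristic $0$. Then either $A$ has a maximal subfield whose Galois closure is cyclic or dihedral over $K$, or $A$ contains a $5$-dimensional $K$-subspace consisting of special elements.
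\end{thm}

In Section \ref{sec cyclic} we assume that $\sqrt5\in K$. We show that the quadratic form $l^2-5q$ on this subspace has a zero over an extension of degree $5$, and hence over $K$ by Springer's theorem. Such a zero generates a subfield with cyclic or dihedral Galois closure. At this point the theorem of Rowen--Saltman and Matzri applies, and we include a short proof of the case we need.

In Section \ref{sec char p} we deduce Theorem \ref{main} in positive characteristic by lifting, and we record two consequences.

\subsection{Remaining questions}
We leave two natural questions open.

\medskip
\noindent{\bf Question 1.} Does Theorem \ref{main} hold over every field?

The root of $X^2-X-1$ is used only in Proposition \ref{isotropic} and Lemma \ref{dickson}. It would be enough to choose the subspace in Theorem \ref{subspace} so that $l$ and $q$ have a common non-trivial zero on it. We do not know whether this is always possible.

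\medskip
\noindent{\bf Question 2.} Is every division algebra of degree $7$ over a field containing $\mathbb C$ cyclic?

Our argument depends on the geometry of five points in $\mathbb P^3$, and we know of no analogue in higher degree.

\section{Special elements}\label{sec special}

\subsection{Setup}
Until Section \ref{sec char p}, $K$ is a field of characteristic $0$ with algebraic closure $\Kb$, and $\Gamma=\Gal(\Kb/K)$. We fix a central division algebra $A$ of degree $5$ over $K$. A field used as a subscript denotes extension of scalars. The reduced characteristic polynomial of $x\in A_\Kb$ is written as
$$
P_x(X)=X^5-e_1(x)X^4+e_2(x)X^3-e_3(x)X^2+e_4(x)X-e_5(x).
$$
Each $e_k$ is a form of degree $k$ defined over $K$, with $e_1=\Trd$ and $e_5=\Nrd$.

We will use two classical theorems. Both hold over arbitrary fields.

\begin{thm}[Springer \cite{Sp}; see {\cite[Corollary 18.5]{EKM}}]\label{springer}
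A quadratic form that has a non-trivial zero over a finite extension of odd degree has a non-trivial zero over the ground field.
\end{thm}

\begin{thm}[Albert {\cite[Chapters VII and XI]{Al2}}]\label{albert}
A central division algebra of prime degree $p$ is cyclic if it contains a non-central element whose $p$-th power is central.
\end{thm}

\subsection{The forms $F_3$ and $F_4$}
We have
$$
X(X^2+lX+q)^2=X^5+2lX^4+(l^2+2q)X^3+2lqX^2+q^2X.
$$
Accordingly, we define forms $l$, $q$, $F_3$, $F_4$ on $A$, of degrees $1,2,3,4$, by
$$
e_1=-2l,\qquad e_2=l^2+2q,\qquad F_3=e_3+2lq,\qquad F_4=e_4-q^2 .
$$

\begin{defn}
An element $x\in A_\Kb$ is \emph{special} if $F_3(x)=F_4(x)=0$, or equivalently if
$$
P_x(X)=X\bigl(X^2+l(x)X+q(x)\bigr)^2-\Nrd(x).
$$
\end{defn}

For a polynomial function $f$ on $A_\Kb$, we define the gradient $\nabla f(x)\in A_\Kb$ by $df_x(z)=\Trd(\nabla f(x)\,z)$.

\begin{lem}\label{gradients}
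Put $Q(x)=x^2+l(x)x+q(x)$. Then
$$
\nabla F_3(x)=Q(x),\qquad \nabla F_4(x)=F_3(x)-\bigl(x+l(x)\bigr)Q(x).
$$
\end{lem}

\begin{proof}
Differentiating the determinant gives the standard formula
$$
\nabla e_k=e_{k-1}-e_{k-2}x+\dots+(-x)^{k-1},\qquad e_0=1.
$$
The cases $k=1,2$ give $\nabla l=-\frac12$ and $\nabla q=-\frac12(x+l)$. Therefore
$$
\nabla F_3=(l^2+2q+2lx+x^2)-q-l(x+l)=x^2+lx+q.
$$
Similarly, using $e_3=F_3-2lq$, we get
\begin{align*}
\nabla F_4&=F_3-2lq-(l^2+2q)x-2lx^2-x^3+q(x+l)\\
&=F_3-(x+l)(x^2+lx+q).\qedhere
\end{align*}
\end{proof}

\subsection{Squares}
Our supply of special elements comes from the next lemma.

\begin{lem}\label{squares}
Let $y\in A_\Kb$ satisfy $\Trd(y)=\Trd(y^3)=0$. Then $y^2$ is special. If moreover $y$ is invertible, then
$$
\nabla F_3(y^2)=\Nrd(y)\,y^{-1},\qquad \nabla F_4(y^2)=-\Nrd(y)\bigl(y+l(y^2)\,y^{-1}\bigr).
$$
\end{lem}

\begin{proof}
By Newton's identities, $P_y(T)=T^5+aT^3+bT-\Nrd(y)$ for some $a,b\in\Kb$. Since $P_{y^2}(T^2)=-P_y(T)P_y(-T)$, we obtain
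$$
P_{y^2}(X)=X(X^2+aX+b)^2-\Nrd(y)^2 .
$$
So $y^2$ is special, with $l(y^2)=a$ and $q(y^2)=b$. The Cayley--Hamilton identity for $y$ now reads $y\,Q(y^2)=\Nrd(y)$, and both formulas follow from Lemma \ref{gradients}.
\end{proof}

\section{Quintuples of square-zero elements}\label{sec quintuples}

\subsection{The space $\N$}
Choose a maximal subfield $E$ of $A$, and let $\sigma_1,\dots,\sigma_5$ be its $K$-embeddings into $\Kb$. When $E$ is used as a field of scalars, we identify it with $\sigma_1(E)$. Since $E$ splits $A$, we can write $A_E=\End_E(V)$ with $\dim_EV=5$. Fix a $2$-dimensional subspace $U\subset V$ and put
$$
\Lambda=\{n\in A_E\ |\ n(V)\subset U,\ n(U)=0\}.
$$
This is a $6$-dimensional $E$-subspace consisting of elements with square zero.

For $n\in\Lambda$ let $n_i=(\mathrm{id}_A\otimes\sigma_i)(n)\in A_\Kb=\End(V_\Kb)$. By the Skolem--Noether theorem there are $2$-dimensional subspaces $U_i\subset V_\Kb$, independent of $n$, such that $n_i(V_\Kb)\subset U_i$ and $n_i(U_i)=0$. The group $\Gamma$ permutes the $n_i$. So $n\mapsto\sum_in_i$ is a $K$-linear map from $\Lambda$ to the space of elements of $A$ with reduced trace zero. These two spaces have dimensions $30$ and $24$ over $K$. Hence the kernel
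$$
\N=\{n\in\Lambda\ |\ n_1+\dots+n_5=0\}
$$
has dimension at least $6$.

Let $W=E/K$, the quotient of $K$-vector spaces. The embeddings $\sigma_i$ identify $W_\Kb$ with $\Kb^5/\Kb\cdot(1,\dots,1)$. We denote by $p_1,\dots,p_5\in W_\Kb$ the images of the standard basis vectors. Any four of them are linearly independent, they are permuted by $\Gamma$, and $p_1$ is defined over $E$.

For $n\in\N$ we define a linear map
$$
y_n:W_\Kb\to A_\Kb,\qquad y_n(c_1,\dots,c_5)=\sum_ic_in_i .
$$
It is defined over $K$, and $y_n(p_i)=n_i$. If $n\ne0$ then $y_n$ is non-zero, so it takes a non-zero value on $W$. Since $A$ is a division algebra,
\begin{equation}\label{delta}
\delta_n=\Nrd\circ\,y_n\quad\text{is a non-zero quintic form on $W$ for every $n\neq0$.}
\end{equation}

\subsection{Vanishing of the cubic trace form}

\begin{lem}\label{cubic}
Let $n\in\N$ and $y,y'\in y_n(W_\Kb)$. Then
$$
\Trd(y)=\Trd(y^3)=\Trd(y\,y'^2)=0 .
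$$
\end{lem}

\begin{proof}
The first trace vanishes because the $n_i$ are nilpotent. The trace $\Trd(n_in_jn_k)$ vanishes whenever two of the indices agree. For distinct indices put
$$
t_{ijk}=\Trd(n_in_jn_k+n_in_kn_j).
$$
This depends only on the set $\{i,j,k\}$. Now multiply the equality
$$
(n_1+n_2)^2=(n_3+n_4+n_5)^2
$$
by $n_3$ and take traces. We get $t_{123}=t_{345}$. In the same way $t_I=t_J$ for any two triples with $|I\cap J|=1$. The graph on triples defined by this relation is the Petersen graph, which is connected. So all $t_I$ have a common value $t$. Finally,
$$
0=\sum_k\Trd\bigl(n_k(n_1n_2+n_2n_1)\bigr)=3t .
$$
Thus $\Trd(y^3)$ vanishes identically on $y_n(W_\Kb)$. Polarization gives $\Trd(y\,y'^2)=0$.
\end{proof}

\subsection{Dependence on $n$}
Any two non-zero quintuples differ by right multiplication by an element of $A$. This is what will make the condition in Proposition \ref{all special} linear.

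\begin{lem}\label{right mult}
Fix a non-zero $m\in\N$. There is an injective $K$-linear map $\N\to A$, $n\mapsto b_n$, such that $y_n(c)=y_m(c)\,b_n$ for all $c\in W_\Kb$.
\end{lem}

\begin{proof}
Let $\iota:\bigoplus_iU_i\to V_\Kb$ be the sum map. For $n\in\N$ consider
$$
B_n:V_\Kb\to\bigoplus_iU_i,\qquad v\mapsto(n_1v,\dots,n_5v).
$$
Its image lies in $\ker\iota$. By \eqref{delta} there is $c_0\in W$ such that $y_m(c_0)$ is invertible. Hence $\iota$ is surjective and $B_m$ is injective. So $\ker\iota$ has dimension $10-5=5$, and $B_m$ is an isomorphism onto $\ker\iota$.

It follows that $B_n=B_mb_n$ for a unique $b_n\in\End(V_\Kb)$. In other words $n_i=m_ib_n$ for all $i$, and so $y_n=y_mb_n$. The formula $b_n=y_m(c_0)^{-1}y_n(c_0)$ shows that $b_n$ lies in $A$ and is $K$-linear in $n$. Clearly $b_n=0$ implies $n=0$.
\end{proof}

\section{The Segre cubic and a linear space of special elements}\label{sec segre}

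\subsection{Quadrics through five points}
Let $I$ be the $K$-vector space of quadratic forms on $W$ that vanish at $p_1,\dots,p_5$. Let $S=I^*$, and let
$$
\nu:W\to S
$$
be the quadratic map given by evaluation. We denote by $S_i\subset S_\Kb$ the image of the differential $d\nu_{p_i}$. A form $h\in I_\Kb$, viewed as a linear form on $S_\Kb$, vanishes on $S_i$ if and only if the quadric $h=0$ is singular at $p_i$.

The next lemma is the classical description of the Segre cubic (see \cite[Chapter 9]{Do}). We recall the proof.

\begin{lem}\label{segre}
\begin{enumerate}
\item We have $\dim S=5$. The closure of $\nu(W_\Kb)$ is the zero set of an absolutely irreducible cubic form $\Sigma$ on $S$, defined over $K$.
\item The map $d\nu_{p_i}$ induces an isomorphism $W_\Kb/\Kb p_i\simeq S_i$. Moreover $\bigcap_iS_i=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Normalize the coordinates on $W_\Kb$ by $c_5=0$. By Galois descent, $I_\Kb$ is the space of all forms $\sum_{i<j\le4}a_{ij}c_ic_j$ with $\sum a_{ij}=0$. It has dimension $5$ and is spanned by
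\begin{align*}
u_1&=c_1(c_2-c_4),& u_2&=c_2(c_3-c_4),& u_3&=c_3(c_1-c_4),\\
u_4&=c_1(c_3-c_4),& u_5&=c_2(c_1-c_4),& u_6&=c_3(c_2-c_4),
\end{align*}
subject to the relation $u_1+u_2+u_3=u_4+u_5+u_6$. Since $u_1u_2u_3=u_4u_5u_6$ on $W_\Kb$, the image of $\nu$ lies in the cubic
$$
u_1u_2u_3-u_4u_5(u_1+u_2+u_3-u_4-u_5)=0 .
$$
This polynomial has degree one in $u_1$, with coprime coefficients, so it is irreducible. The ratios
$$
u_1/u_6=c_1/c_3,\qquad u_2/u_4=c_2/c_1,\qquad u_1/u_4=(c_2-c_4)/(c_3-c_4)
$$
determine a general $c$ up to a scalar. So the image of $\nu$ has dimension $4$ and is dense in the cubic. As $\nu$ is defined over $K$, the cubic has an equation $\Sigma$ over $K$. This proves (1).

The forms in $I_\Kb$ that are singular at $p_i$ correspond to the conics through four points of a plane, no three of which are collinear. They form a $2$-dimensional space, so $\dim S_i=3$. Since $d\nu_{p_i}(p_i)=2\nu(p_i)=0$, the first claim of (2) follows. Each $u_k$ is singular at one of the points $p_i$, so each $u_k$ vanishes on $\bigcap_iS_i$. Hence this intersection is zero.
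\end{proof}

\subsection{The map $s_n$}
Let $n\in\N$. The coordinates of $y_n(c)^2$ in a basis of $A$ are quadratic forms in $c$. They vanish at the points $p_i$, because $n_i^2=0$. So they belong to $I$, and there is a unique $K$-linear map
$$
s_n:S\to A\qquad\text{such that}\qquad s_n(\nu(c))=y_n(c)^2 .
$$
Differentiating at $p_i$, we get
\begin{equation}\label{tangent}
s_n(d\nu_{p_i}(c))=n_i\,y_n(c)+y_n(c)\,n_i .
\end{equation}
The vectors $\nu(c)$ span $S$. So Lemma \ref{cubic} gives
\begin{equation}\label{orth}
\Trd\bigl(y_n(c)\,s_n(u)\bigr)=0\qquad\text{for all } c\in W_\Kb,\ u\in S_\Kb .
\end{equation}

\begin{prop}\label{all special}
There is a non-zero $n\in\N$ such that $s_n(u)$ is special for all $u\in S_\Kb$.
\end{prop}

\begin{proof}
By Lemmas \ref{cubic} and \ref{squares}, the element $s_n(\nu(c))$ is special for all $n$ and $c$. So the forms $F_3\circ s_n$ and $F_4\circ s_n$ vanish on the Segre cubic, and
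$$
F_3\circ s_n=\alpha_n\Sigma,\qquad F_4\circ s_n=L_n\Sigma
$$
for a constant $\alpha_n$ and a linear form $L_n$ on $S$. Suppose that $y=y_n(c)$ is invertible. We differentiate these two identities at $\nu(c)$ in the direction $u\in S_\Kb$. By Lemma \ref{squares} and \eqref{orth}, the result is
\begin{align}
\alpha_n\,d\Sigma_{\nu(c)}(u)&=\Nrd(y)\Trd\bigl(y^{-1}s_n(u)\bigr),\label{d3}\\
L_n(\nu(c))\,d\Sigma_{\nu(c)}(u)&=-l(y^2)\Nrd(y)\Trd\bigl(y^{-1}s_n(u)\bigr).\label{d4}
\end{align}

We first find $n\ne0$ with $\alpha_n=0$. Fix a non-zero $m\in\N$. Since $K$ is infinite, \eqref{delta} and Lemma \ref{segre} allow us to choose $c\in W$ with $\delta_m(c)\neq0$ and $d\Sigma_{\nu(c)}\ne0$. Then choose $c'\in W$ with $d\Sigma_{\nu(c)}(\nu(c'))\neq0$. Put $z=y_m(c)$ and $z'=y_m(c')$.

For every non-zero $n\in\N$, the element $b_n\in A$ of Lemma \ref{right mult} is non-zero, hence invertible. So $y_n(c)=zb_n$ is invertible, and
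$$
\Trd\bigl(y_n(c)^{-1}s_n(\nu(c'))\bigr)=\Trd\bigl(b_n^{-1}z^{-1}z'b_nz'b_n\bigr)=\Trd\bigl(z^{-1}z'b_nz'\bigr).
$$
The right-hand side is a $K$-linear form in $n$. As $\dim_K\N\ge2$, it vanishes at some non-zero $n$. For this $n$, equation \eqref{d3} with $u=\nu(c')$ gives $\alpha_n=0$.

We keep this $n$ and now let $c\in W_\Kb$ vary. For general $c$ the element $y_n(c)$ is invertible and $d\Sigma_{\nu(c)}\ne0$. The right-hand side of \eqref{d3} is zero for all $u$, so the right-hand side of \eqref{d4} is zero as well. Hence $L_n(\nu(c))=0$ for general $c$. These vectors span $S_\Kb$, so $L_n=0$.
\end{proof}

\begin{rem}
The following example in a matrix algebra illustrates the role of the linear condition. It is not used below. Let $(x_i)=(0,1,2,3,5)$, with indices in $\mathbb Z/5$. Suppose that $\sum\lambda_ix_i^k=0$ for $k=0,1,2$. Then the matrix $n=((x_i-x_j)\lambda_j)$ has square zero and zero diagonal. So its five conjugates by the powers of $\diag(1,\zeta,\dots,\zeta^4)$ have sum zero. Their span contains the matrices $n^{\pm}$ obtained from $n$ by keeping only the entries in positions $(i,i\pm1)$. Thus $x=n^+n^-+n^-n^+$ is a linear combination of squares of elements of this span.

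For $\lambda=(4,-15,20,-10,1)$ we get $x=20\diag(-2,18,25,12,-3)$, which is not special. For $\lambda=(-22,45,-10,-20,7)$ we get $x=10\,y^2$ with $y=\diag(22,-12,5,6,-21)$. Here $\tr y=\tr y^3=0$, so $x$ is special.
\end{rem}

\subsection{Injectivity}
Let $G$ be the image of $\Gamma$ in the group of permutations of $\sigma_1,\dots,\sigma_5$. A transitive permutation group on five letters is cyclic of order $5$, dihedral of order $10$, or doubly transitive.

\begin{prop}\label{injective}
Assume that $G$ is doubly transitive. Then $s_n$ is injective for every non-zero $n\in\N$.
\end{prop}

\begin{proof}
Consider the quintic form $D=\Nrd\circ\,s_n$ on $S$. We have $D\circ\nu=\delta_n^2$, so $D\neq0$ by \eqref{delta}. The element \eqref{tangent} has rank at most $4$, so $D$ vanishes on every $S_i$.

Suppose that $s_n(u)=0$ for some non-zero $u\in S$. The vector $u$ is $\Gamma$-invariant, so if it lay in one $S_i$ it would lie in all of them. By Lemma \ref{segre}(2) it therefore lies in none. So $S_i+\Kb u$ is a hyperplane, and $D$ vanishes on it. Let $h_i\in I_\Kb$ be an equation of this hyperplane. As a quadratic form on $W_\Kb$, it is singular at $p_i$.

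If two of the $h_i$ were proportional, then all five would be, by double transitivity. This is impossible, since a non-zero quadratic form cannot be singular at a spanning set of vectors. So $D$ is a multiple of $h_1\cdots h_5$, and on $W_\Kb$ we obtain
$$
\delta_n^2=\mathrm{const}\cdot h_1h_2h_3h_4h_5 .
$$
If the quadratic form $h_1$ were irreducible, it would occur exactly once on the right, which cannot happen in a square. So $h_1=0$ is a union of two planes in $\mathbb P(W_\Kb)$, both passing through $p_1$. Together they contain $p_2,\dots,p_5$, so one of them is spanned by three of the five points. Such a plane has an equation $c_j=c_k$ with $j\neq k$.

Hence $c_j-c_k$ divides $\delta_n$. But $\delta_n$ is defined over $K$, so it is then divisible by all ten differences of coordinates. This is absurd for a non-zero form of degree $5$.
\end{proof}

Propositions \ref{all special} and \ref{injective} together prove Theorem \ref{subspace}.

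\section{Cyclicity in characteristic $0$}\label{sec cyclic}

\subsection{An isotropic vector}
In this section we assume that $K$ contains an element $\varphi$ with $\varphi^2=\varphi+1$. Note that
\begin{equation}\label{golden}
(1+\varphi^2)^2=5\varphi^2 .
\end{equation}

\begin{prop}\label{isotropic}
For every $n\in\N$ the quadratic form $(l^2-5q)\circ s_n$ has a non-trivial zero in $S$.
\end{prop}

\begin{proof}
By Theorem \ref{springer} it is enough to find a non-trivial zero in $S_E$. Recall that $p_1\in W_E$ and $n_1=n\in\End_E(V)$.

Let $c\in W_E$ and $y=y_n(c)$. The operator $ny$ maps $V$ into $U$. Let $M(c)\in\End_E(U)$ be its restriction to $U$. By \eqref{tangent}, the element $x=s_n(d\nu_{p_1}(c))$ equals $ny+yn$. Since $n^2=0$, we have
$$
\Trd(x)=2\tr M(c),\qquad \Trd(x^2)=2\Trd(nyny)=2\tr\bigl(M(c)^2\bigr).
$$
By definition $l(x)=-\frac12\Trd(x)$ and $q(x)=\frac18\Trd(x)^2-\frac14\Trd(x^2)$. Therefore
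$$
l(x)=-\tr M(c),\qquad q(x)=\det M(c).
$$

Choose a basis of $U$ and consider the subspace
$$
T=\left\{\begin{pmatrix}\varphi^2a&b\\0&a\end{pmatrix}\ \middle|\ a,b\in E\right\}\subset\End_E(U).
$$
It has codimension $2$, and by \eqref{golden} its elements satisfy $\tr^2=5\det$. The linear map $M$ kills $p_1$, so it is defined on the $3$-dimensional space $W_E/Ep_1$. Hence there is $c\in W_E$, not in $Ep_1$, with $M(c)\in T$. The vector $d\nu_{p_1}(c)\in S_E$ is non-zero by Lemma \ref{segre}(2), and it is a zero of $(l^2-5q)\circ s_n$.
\end{proof}

\subsection{A dihedral subfield}
The equation $l^2=5q$ turns the characteristic polynomial of a special element into a shifted de Moivre quintic.

\begin{lem}\label{dickson}
Let $x\in A$ be a non-zero special element with $l(x)^2=5q(x)$. Then $K(x)$ has degree $5$ over $K$, and its Galois closure is cyclic of degree $5$ or dihedral of degree $10$.
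\end{lem}

\begin{proof}
Write $l(x)=-5a$, so that $q(x)=5a^2$. Put $w=x-2a$. Substituting $X=Y+2a$ into $P_x(X)=X(X^2-5aX+5a^2)^2-\Nrd(x)$, we get
$$
P_w(Y)=Y^5-5a^2Y^3+5a^4Y-b,\qquad b=\Nrd(x)-2a^5 .
$$
In particular $\Trd(w)=0$. If $w$ were central we would have $w=0$ and $P_w=Y^5$, hence $a=0$ and $x=0$. So $w$ is not central. Therefore $K(x)=K(w)$ has degree $5$, and $P_w$ is the minimal polynomial of $w$. In particular $b\neq0$.

Choose $z\in\Kb^\times$ with $z^5+a^{10}z^{-5}=b$, and let $\zeta$ be a primitive fifth root of unity. The roots of $P_w$ are
$$
w_j=\zeta^jz+\zeta^{-j}a^2z^{-1},\qquad j\in\mathbb Z/5 .
$$
An element of $\Gamma$ sends $z$ to $\zeta^kz$ or to $\zeta^ka^2z^{-1}$ for some $k$. Since $\zeta+\zeta^{-1}\in\mathbb Q(\varphi)\subset K$, it sends $\zeta$ to $\zeta^{\pm1}$. So $\Gamma$ permutes the roots through maps of the form $j\mapsto\pm j+k$.
\end{proof}

\begin{cor}\label{dihedral subfield}
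The algebra $A$ has a maximal subfield whose Galois closure over $K$ is cyclic of degree $5$ or dihedral of degree $10$.
\end{cor}

\begin{proof}
If $G$ is not doubly transitive, then $E$ is such a subfield. Otherwise take $n$ as in Proposition \ref{all special}, and take a non-trivial zero $u\in S$ as in Proposition \ref{isotropic}. The element $x=s_n(u)$ is non-zero by Proposition \ref{injective}, so Lemma \ref{dickson} applies to it.
\end{proof}

\subsection{Dihedral algebras}
The following result is due to Rowen and Saltman \cite{RS} when $K$ contains the fifth roots of unity, and to Matzri \cite{Ma} in general. We give a proof by one more application of Springer's theorem.

\begin{prop}\label{dihedral cyclic}
Suppose that $A$ has a maximal subfield $F$ whose Galois closure over $K$ is dihedral of degree $10$. Then $A$ is cyclic.
\end{prop}

\begin{proof}
Label the primitive idempotents $\pi_i$ of $F_\Kb$ by $i\in\mathbb Z/5$, so that $\Gamma$ acts through the group of all maps $i\mapsto\pm i+k$. Elements of $F$ are then the families $(v_i)\in\Kb^5$ with $g(v_i)=v_{gi}$ for all $g\in\Gamma$. We identify $A_\Kb$ with a matrix algebra in which the $\pi_i$ are the diagonal matrix units.

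Let $x$ be a matrix whose entries vanish outside the positions $(i,i\pm1)$. Such a matrix is supported on the edges of a pentagon. To the edge opposite the vertex $k$ we attach the number
$$
\beta_k(x)=x_{k+2,k+3}\,x_{k+3,k+2}=\Trd(\pi_{k+2}\,x\,\pi_{k-2}\,x).
$$
Expanding the principal minors, we find
\begin{equation}\label{pentagon}
P_x(X)=X^5-\Bigl(\sum_k\beta_k(x)\Bigr)X^3+\Bigl(\sum_k\beta_k(x)\beta_{k+2}(x)\Bigr)X-\Nrd(x).
\end{equation}

The space of these matrices is $\Gamma$-stable, so it contains a non-zero element $x\in A$. Since $\Gamma$ is transitive on the ten positions $(i,i\pm1)$, all ten entries of $x$ are non-zero. So the family $\beta=(\beta_k(x))$ is an element of $F^\times$. For $t\in F^\times$ put
$$
x_t=\sum_{i\in\mathbb Z/5}\ \sum_{\varepsilon=\pm1}t_i\,t_{i-\varepsilon}\,t_{i-2\varepsilon}\ \pi_i\,x\,\pi_{i+\varepsilon}.
$$
This is a non-zero $\Gamma$-invariant element with zero diagonal, so it is a non-central element of $A$. It satisfies
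$$
\beta_k(x_t)=(t_{k+2}t_{k+1}t_k)(t_{k+3}t_{k+4}t_k)\,\beta_k=N_{F/K}(t)\,t_k\beta_k .
$$

Now consider the quadratic form $\sum_kv_kv_{k+2}$ on the space of elements $v\in F$ of trace zero. It takes values in $K$. Let $\rho$ be the automorphism of the Galois closure corresponding to $i\mapsto-i$. Its fixed field has degree $5$ over $K$. Choose $c\ne0$ with $\rho(c)=-c$. The vector $(v_0,\dots,v_4)=(0,0,c,-c,0)$ is defined over this fixed field, has trace zero, and is a zero of the form. By Theorem \ref{springer} there is $v\in F^\times$ with
$$
\sum_kv_k=\sum_kv_kv_{k+2}=0 .
$$
For $t=v/\beta$, formula \eqref{pentagon} shows that $x_t^5\in K$. So $A$ is cyclic by Theorem \ref{albert}.
\end{proof}

Corollary \ref{dihedral subfield} and Proposition \ref{dihedral cyclic} prove Theorem \ref{main} in characteristic $0$.

\section{Positive characteristic and consequences}\label{sec char p}

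\subsection{Lifting to characteristic $0$}
Let now $K$ be a field of characteristic $p>0$ containing a root of $X^2-X-1$. Let $A$ be a central division algebra of degree $5$ over $K$.

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $R_0$ be a Cohen ring of $K$. If $p\ne5$, put $R=R_0$. The polynomial $X^2-X-1$ is then separable modulo $p$, so it has a root in $R$ by Hensel's lemma. If $p=5$, put $R=R_0[\sqrt5]$. In both cases $R$ is a complete discrete valuation ring with residue field $K$. Its field of fractions $\widetilde K$ has characteristic $0$ and contains a root of $X^2-X-1$.

Since $R$ is complete, $A$ lifts to an Azumaya algebra $\mathcal A$ over $R$ \cite[Th\'eor\`eme 6.1]{Gr}. Put $\widetilde A=\mathcal A\otimes_R\widetilde K$. An element of $\mathcal A$ with non-zero image in $A$ is a unit. So every non-zero element of $\widetilde A$ is the product of a unit of $\mathcal A$ and a power of a uniformizer of $R$. It follows that $\widetilde A$ is a division algebra, with the same value group as $\widetilde K$ and with residue algebra $A$.

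By the case of characteristic $0$, the algebra $\widetilde A$ contains a cyclic extension $\widetilde L/\widetilde K$ of degree $5$. Its ramification index is $1$, so its residue field $L\subset A$ has degree $5$ over $K$. The residue extension of a Galois extension is normal \cite[Chapter I, \S7]{Se}. So $L/K$ is either cyclic or purely inseparable. In the first case $A$ is cyclic by definition, and in the second case by Theorem \ref{albert}.
\end{proof}

\subsection{Consequences}

\begin{cor}
Let $K$ be a field in which $X^2-X-1$ has a root. Then every central division algebra over $K$ whose degree divides $30$ is cyclic.
\end{cor}

\begin{proof}
Such an algebra is a tensor product of division algebras whose degrees are distinct primes among $2$, $3$ and $5$. The factors are cyclic, by \cite{We} in degree $3$ and by Theorem \ref{main} in degree $5$. A tensor product of cyclic extensions of coprime degrees is a cyclic extension.
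\end{proof}

Recall that the essential dimension $\ed_k(\mathrm{PGL}_5)$ is the smallest integer $d$ such that every central simple algebra of degree $5$ over an extension of $k$ descends to a subfield of transcendence degree at most $d$ over $k$.

\begin{cor}
Let $k$ be a field that contains a primitive fifth root of unity or has characteristic $5$. Then $\ed_k(\mathrm{PGL}_5)=2$.
\end{cor}

\begin{proof}
A central simple algebra of degree $5$ over $K\supset k$ is either split or a division algebra. By Theorem \ref{main} and Kummer or Artin--Schreier theory, it is isomorphic to $(a,b)_\zeta$ in the first case, and to
$$
K\langle x,y\rangle/(x^5-x-a,\ y^5-b,\ yx-(x+1)y)
$$
in the second. So it descends to $k(a,b)$, and $\ed_k(\mathrm{PGL}_5)\le2$. For independent variables $a,b$, these are division algebras over $\overline k(a,b)$. By Tsen's theorem they do not descend to a subfield of transcendence degree at most $1$.
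\end{proof}

\end{document}
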